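\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\fc}{f_{\mathrm{cvx}}}
\newcommand{\fn}{f_{\mathrm{ncvx}}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}

\title{A Constant-Factor Approximation for Min-Sum $k$-Clustering\\ via Convex and Non-Convex Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
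An instance of min-sum $k$-clustering consists of $n$ points in a metric space and an integer $k$. The task is to partition the points into $k$ clusters so as to minimize the sum of the distances over all pairs that share a cluster. We give a deterministic polynomial time algorithm with a constant approximation factor. To our knowledge, the best previous factor was $O(\log n)$, and constant factors for unrestricted $k$ required either extra clusters or discarded points. The result also holds for squared Euclidean distances and for balanced $k$-median.

The algorithm works with two programs, following a scheme that Brown, Laddha, Pittu, and Singh developed for weighted Nash Social Welfare. From a convex relaxation we obtain a cheap mixture of two clusterings. A non-convex program then replaces the intersection graph of these clusterings by a forest, on which the mixture can be rounded.
\end{abstract}

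\section{Introduction}

The input to min-sum $k$-clustering is a set $V$ of $n$ points, a metric $d$ on $V$, and an integer $k\geq 1$. A \emph{clustering} $\cC$ is a partition of $V$, and its cost is
\[
\cost(\cC)=\sum_{C\in\cC}\cost(C),\qquad\text{where}\qquad \cost(C)=\sum_{\{x,y\}\subseteq C}d(x,y).
\]
We write $\opt$ for the least cost of a clustering with at most $k$ clusters. Splitting a cluster never raises the cost, so for $k\le n$ one may equally ask for exactly $k$ clusters.

The objective goes back to Sahni and Gonzalez~\cite{SG76}. Unlike $k$-median and $k$-means, it makes no reference to centers and it penalizes large clusters. Its approximability is also much less understood. Bartal, Charikar, and Raz~\cite{BCR01} gave a polylogarithmic approximation in 2001. Behsaz, Friggstad, Salavatipour, and Sivakumar~\cite{BFSS19} improved the factor to $O(\log n)$, which is the best guarantee we know of for general metrics. On the negative side, a factor of $1.415$ is NP-hard~\cite{CKL21}. These results leave open whether a constant factor is possible. We show that it is.

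\subsection{Our Results and Contributions}

Our results hold for \emph{$\tau$-relaxed metrics}, defined in Section~\ref{sec:prelim}. A metric has $\tau=1$, and the $p$-th power of a metric has $\tau=10^{p-1}$.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial time algorithm (Algorithm~\ref{alg:main}) that, given $k$ and a rational $\tau$-relaxed metric, returns a clustering $\cC$ with $|\cC|\leq k$ and
\[
\cost(\cC)\leq 6000\,\tau^2\cdot\opt .
\]
\end{theorem}

In particular, both metric and squared Euclidean min-sum $k$-clustering have constant-factor approximations, for all $k$ and in every dimension. The constant is large, and we have not tried to optimize it.

In the related \emph{balanced $k$-median} problem, the metric space also contains a set $F$ of candidate centers, and a cluster $C$ costs $\min_{c\in F}|C|\sum_{x\in C}d(x,c)$. Several clusters may use the same center. Appendix~\ref{app} derives the following consequence.

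\begin{corollary}\label{cor:bkm}
Metric balanced $k$-median has a deterministic polynomial time $O(1)$-approximation.
\end{corollary}

\textbf{Interpolating between clusterings.} Our second result implies that the optimal cost, as a function of $k$, is convex up to a constant factor.

\begin{theorem}\label{thm:interp}
Let $\cA,\cB$ be clusterings of a $\tau$-relaxed metric with $|\cA|\leq k<|\cB|$, and define $a\in(0,1]$ by $k=a|\cA|+(1-a)|\cB|$. In polynomial time one can find a clustering $\cC$ with $|\cC|\leq k$ and
\[
\cost(\cC)\leq 46\tau\,\bigl(a\cdot\cost(\cA)+(1-a)\cdot\cost(\cB)\bigr).
\]
\end{theorem}

\subsection{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Throughout, $d$ is symmetric and non-negative, with $d(x,x)=0$. After scaling, its values are integers. For $S,T\subseteq V$, not necessarily disjoint, let $d(S,T)=\sum_{x\in S}\sum_{y\in T}d(x,y)$. Thus $d(C,C)=2\,\cost(C)$. We write $d(x,T)$ for the sum $d(\{x\},T)$, and $\alpha(S)$ for $\sum_{x\in S}\alpha_x$.

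\paragraph{Relaxed Metrics.} Let $d_h(x,y)$ be the least total $d$-length of a walk from $x$ to $y$ with at most $h$ steps. Then $d_h$ is non-increasing in $h$, and $d_{h+h'}(x,z)\leq d_h(x,y)+d_{h'}(y,z)$. For $\tau\geq 1$, we call $d$ a \emph{$\tau$-relaxed metric} if $d\leq\tau\, d_{10}$. The value $\tau=10^{p-1}$ for $p$-th powers, $p\geq 1$, follows from convexity. A reader interested only in metrics can take $\tau=1$ and $d_h=d$ everywhere.

\paragraph{Stars.} As in~\cite{GH98,BCR01}, we compare a cluster with a star. For $c\in V$, let $g(C,c)=|C|\cdot d(c,C)$.

\begin{claim}\label{cl:star}
Every non-empty $S\subseteq V$ satisfies $\min_{c\in V}g(S,c)\leq 2\,\cost(S)$. Moreover, for all $x,c\in V$,
\begin{align}
\cost(S)&\leq\tau\,|S|\sum_{u\in S}d_5(u,c),\label{eq:inside}\\
d(x,S)&\leq\tau\Bigl(|S|\,d_5(x,c)+\sum_{u\in S}d_5(u,c)\Bigr).\label{eq:cross}
\end{align}
\end{claim}

\begin{proof}
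The average of $g(S,c)$ over $c\in S$ is $d(S,S)$. For the two displays, sum $d(x,u)\leq\tau\,(d_5(x,c)+d_5(u,c))$ over the relevant pairs.
\end{proof}

\subsection{Technical Overview}

Brown, Laddha, Pittu, and Singh~\cite{BLPS24} approximate weighted Nash Social Welfare with two programs. One is convex, and can be solved but is hard to round. The other is non-convex, but becomes linear once part of the solution is held fixed, so its support can be reduced to a forest at no loss. They solve the first program, bound the difference between the two objectives, and then prune and round the forest. We follow the same plan with different programs.

\paragraph{The convex program.} We use the configuration relaxation, which has a variable for every non-empty $C\subseteq V$:
\begin{equation}\label{cvx}\tag{CVX}
\min\ \fc(\bz)=\sum_C\cost(C)\,z_C\quad\text{s.t.}\quad \sum_{C\ni x}z_C=1\ \ \forall x\in V,\quad\sum_C z_C\leq k,\quad \bz\geq 0.
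\end{equation}
Its optimal value $\lp$ is at most $\opt$. For $\cA,\cB$ and $a$ as in Theorem~\ref{thm:interp}, the \emph{mixture} $\bz=a\mathbf{1}_{\cA}+(1-a)\mathbf{1}_{\cB}$ is feasible, and $\fc(\bz)=a\cdot\cost(\cA)+(1-a)\cdot\cost(\cB)$. We solve~\eqref{cvx} up to a constant factor by such a mixture.

\begin{theorem}\label{thm:convex}
Let $k<n$ and $\eta\in(0,1]$. In time polynomial in the input size and $\log(1/\eta)$, one can find clusterings $\cA,\cB$ with $|\cA|\leq k<|\cB|$ whose mixture satisfies $\fc(\bz)\leq\tau\,(128\,\lp+\eta)$.
\end{theorem}

Rounding is difficult when $a$ is tiny. We must then close a few clusters of $\cB$ while paying only an $O(a)$ fraction of $\cost(\cA)$. For $k$-median, a displaced point is sent to a nearby open cluster. Here that step can be very expensive, because the point pays in proportion to the size of the cluster it joins. The second program avoids this by moving points only from larger clusters to smaller ones.

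\paragraph{The non-convex program.} Regard $\cA$ and $\cB$ as the two sides of a bipartite graph. A set that occurs in both gives two vertices. Fix a total order $\prec$ on the vertices in which $|D|<|C|$ implies $D\prec C$. Each point $x$ lies in two vertices, which we name $\lo(x)\prec\hi(x)$. Every vertex $C$ splits into
\[
O(C)=\{x:\hi(x)=C\}\qquad\text{and}\qquad L(C)=\{x:\lo(x)=C\}.
\]
We say that $C$ \emph{owns} the points of $O(C)$. There is a variable $b_{CD}$ for each pair $(C,D)$ of the form $(\hi(x),\lo(x))$, and $b_{CD}=0$ for all other pairs. The value $b_{CD}=1$ means that all of $O(C)$ is allowed to move to $D$. The program is
\begin{equation}\label{ncvx}\tag{NCVX}
\begin{aligned}
\min\quad&\fn(\bb)=\sum_D\Bigl[\cost(D)+\cost(O(D))+\sum_C b_{CD}\,d(O(C),D)\\
&\hspace{10em}+\sum_{C\prec C'}b_{CD}\,b_{C'D}\,d(O(C),O(C'))\Bigr]\\
\text{s.t.}\quad&\sum_D b_{CD}=1\quad\forall C\text{ with }O(C)\neq\emptyset,\qquad\bb\geq 0.
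\end{aligned}
\end{equation}
We never solve this program. The mixture supplies a starting point, and the next lemma compares its value with the costs of $\cA$ and $\cB$. The comparison in~\cite{BLPS24} is additive and uses KL-divergence. Ours is multiplicative and uses the triangle inequality.

\begin{lemma}\label{lem:diff}
Set $\overline b_{CD}=|O(C)\cap L(D)|/|O(C)|$ whenever $O(C)\neq\emptyset$. Then $\overline{\bb}$ is feasible for~\eqref{ncvx}, and $\fn(\overline{\bb})\leq 11\tau\,(\cost(\cA)+\cost(\cB))$.
\end{lemma}

The \emph{support graph} of $\bb$ has an edge $\{C,D\}$ whenever $b_{CD}>0$. For $\overline{\bb}$ it is the intersection graph of $\cA$ and $\cB$, which can be dense.

\begin{lemma}\label{lem:forest}
From any feasible point of~\eqref{ncvx}, one can compute in polynomial time an integral feasible point of no larger value. The support graph of an integral feasible point is a forest.
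\end{lemma}

A forest contains many disjoint ways of saving one cluster, and we can choose the cheapest of them. Let $\Delta=|\cB|-|\cA|$.

\begin{theorem}\label{thm:round}
Given an integral feasible point $\bb$ of~\eqref{ncvx} and an integer $1\leq r\leq\Delta/2$, Algorithm~\ref{alg:round} returns in polynomial time a clustering $\cC$ with $|\cC|\leq|\cB|-r$ and
\[
\cost(\cC)\leq\cost(\cB)+\frac{4r}{\Delta}\,\fn(\bb).
\]
\end{theorem}

\subsection{Related Work}

For fixed $k$, Guttmann-Beck and Hassin~\cite{GH98} gave a $2$-approximation, and Fernandez de la Vega, Karpinski, Kenyon, and Rabani~\cite{FKKR03} gave approximation schemes. For unrestricted $k$, the logarithmic guarantees of~\cite{BCR01,BFSS19} use embeddings into trees. Quasi-polynomial approximation schemes are known for special metrics~\cite{NRS23}. The squared Euclidean problem was studied by Schulman~\cite{Sch00} and is APX-hard~\cite{KLRSZ25}.

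The closest earlier results are two bicriteria algorithms. Bartal, Charikar, and Raz~\cite{BCR01} achieve a constant factor with $O(k)$ clusters. Banerjee, Ostrovsky, and Rabani~\cite{BOR21} use $k$ clusters but discard an $\varepsilon$ fraction of the points, with a factor that grows with $1/\varepsilon$.

Several of our ingredients are standard. Dual ascent, the search over a Lagrange multiplier, and the reduction to a mixture of two solutions come from Jain and Vazirani~\cite{JV01}. This framework has been applied to min-sum clustering before~\cite{BCR01,BOR21}. Lemma~\ref{lem:forest} is the method of conditional expectations. Rounding on a pruned forest, as used in~\cite{BLPS24}, goes back to Cole and Gkatzelis~\cite{CG15}. Our contributions are the program~\eqref{ncvx} with its rounding, and the construction of Section~\ref{sec:build}, which clusters every point while paying for each cluster in full.

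\section{Approximation Algorithm}

In a relaxed metric, being at distance zero is an equivalence relation. If it has at most $k$ classes, they form a clustering of cost zero. We therefore assume that there are more than $k$ classes, so that $k<n$ and $\opt\geq 1$.

\begin{algo}[Min-sum $k$-clustering]\label{alg:main}\leavevmode
\begin{enumerate}
\item Compute $\cA,\cB$ by Theorem~\ref{thm:convex} with $\eta=1$. Let $r=|\cB|-k$.
\item If $r>\Delta/2$, return $\cA$.
\item Apply Lemma~\ref{lem:forest} to $\overline{\bb}$ to obtain an integral point $\bb$.
\item Return the output of Algorithm~\ref{alg:round} on $(\bb,r)$.
\end{enumerate}
\end{algo}

We first justify Step 3, and then deduce the two main theorems.

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
Fix a vertex $C$ with $O(C)\neq\emptyset$, and hold all variables outside the row $(b_{CD})_D$ fixed. No term of $\fn$ contains two variables of this row, so $\fn$ is affine in it. The row ranges over a simplex, so it can be replaced by the best unit vector without raising $\fn$. Do this for each row in turn.

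For an integral $\bb$, let $\pi(C)$ be the vertex $D$ with $b_{CD}=1$. Since $\pi(C)\prec C$, every vertex has at most one neighbor below it in the order. The highest vertex of a cycle would have two, so there is no cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
Run Steps 2--4 with $r=|\cB|-k$, and note that $a=r/\Delta$. If $a>1/2$, the output costs $\cost(\cA)\leq 2a\cdot\cost(\cA)$. Otherwise, Theorem~\ref{thm:round} and Lemmas~\ref{lem:diff} and~\ref{lem:forest} give at most $k$ clusters and
\[
\cost(\cC)\leq\cost(\cB)+44\tau a\,(\cost(\cA)+\cost(\cB)).
\]
The coefficient of $\cost(\cB)$ is $1+44\tau a\leq 23\tau\leq 46\tau(1-a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:interp} and~\ref{thm:convex}, the output has at most $k$ clusters, and its cost is at most $46\tau^2(128\,\lp+1)\leq 46\cdot 129\,\tau^2\,\opt\leq 6000\,\tau^2\,\opt$.
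\end{proof}

Letting $\eta\to 0$ in the same argument bounds the integrality gap of~\eqref{cvx} by $5888\,\tau^2$.

\subsection{Rounding an Acyclic Solution}

Let $\bb$ be integral. We root its support forest by taking $\pi(C)$ to be the parent of $C$. For every vertex $D$ and point $x$, define
\[
\widehat D=D\cup\bigcup_{C:\,\pi(C)=D}O(C),\qquad\qquad w_x=\sum_{D:\,x\in\widehat D}d(x,\widehat D).
\]
The set $\widehat D$ contains every point that may end up at $D$, and $w_x$ bounds the cost of moving $x$. For $X\subseteq\cB$, let $N(X)\subseteq\cA$ be its neighborhood in the forest, and let $w(X)=\sum_{B\in X}\sum_{x\in B}w_x$. We call $X$ \emph{deficient} if $|N(X)|<|X|$.

\begin{algo}[Rounding a forest]\label{alg:round}\leavevmode
\begin{enumerate}
\item Find at least $\Delta/2$ pairwise disjoint deficient sets (Lemma~\ref{lem:prune}).
\item Let $X$ be the union of the $r$ sets among them of least weight $w$. Let $Z=(\cB\setminus X)\cup N(X)$.
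\item Assign the points of each $B\in\cB\setminus X$ to $B$.
\item Assign every other point $x$ to a vertex of $Z\cap\{\hi(x),\pi(\hi(x))\}$.
\item Return the non-empty clusters formed at the vertices of $Z$.
\end{enumerate}
\end{algo}

\section{Rounding via the Non-Convex Program}

This section proves Theorem~\ref{thm:round} and Lemma~\ref{lem:diff}. Acyclicity is used only in the following lemma.

\begin{lemma}\label{lem:prune}
In a bipartite forest with sides $\cA,\cB$ and $\Delta=|\cB|-|\cA|>0$, one can find in polynomial time at least $\Delta/2$ pairwise disjoint deficient subsets of $\cB$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The set $Z$ is a vertex cover of the forest. For every point $x$, the set $O(\hi(x))$ is non-empty, so $\{\hi(x),\pi(\hi(x))\}$ is an edge. Hence Step 4 is well defined. Since $X$ is a disjoint union of $r$ deficient sets, $|N(X)|\leq|X|-r$, and so $|Z|\leq|\cB|-r$.

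The cluster formed at a vertex $D$ is a subset of $\widehat D$. Consider two points in it. If both were assigned in Step 3, their distance is counted in $\cost(\cB)$. Otherwise one of them, say $x$, was assigned in Step 4, and their distance is counted in $w_x$. Therefore
\[
\cost(\cC)\leq\cost(\cB)+w(X).
\]

A pair of points of $\widehat D$ lies inside $D$, inside $O(C)$ for a child $C$ of $D$, between such an $O(C)$ and $D$, or between $O(C)$ and $O(C')$ for two children. Each vertex has at most one parent, so summing over $D$ gives $\sum_D\cost(\widehat D)\leq\fn(\bb)$. It follows that $\sum_x w_x=\sum_D d(\widehat D,\widehat D)\leq 2\fn(\bb)$. The deficient sets are disjoint, and $X$ consists of the $r$ lightest among at least $\Delta/2$ of them. Thus $w(X)\leq(2r/\Delta)\cdot 2\fn(\bb)$.
\end{proof}

\subsection{Pruning the Forest}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Root each tree and process it from the leaves upward. Some vertices $B\in\cB$ are declared \emph{free} and receive a set $Y(B)\subseteq\cB$. Some vertices $A\in\cA$ receive a \emph{spare} child $\sigma(A)$.
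\begin{itemize}
\item At $A\in\cA$, pair up the free children arbitrarily. For each pair $B,B'$, output $Y(B)\cup Y(B')$. If a free child is left over, it becomes $\sigma(A)$.
\item A vertex $B\in\cB$ is free if each of its children has a spare child. In particular, a childless $B$ is free. For a free $B$, set
\[
Y(B)=\{B\}\cup\bigcup_{A\text{ child of }B}Y(\sigma(A)).
\]
If $B$ is a free root, output $Y(B)$.
\end{itemize}
Each $Y(B)$ lies in the subtree of $B$ and is used at most once, so the output sets are disjoint.

We claim that $Y(B)$ has at most $|Y(B)|-1$ neighbors other than the parent of $B$. By induction, a child $A$ of $B$ accounts for itself and for at most $|Y(\sigma(A))|-1$ further neighbors. The total is at most $\sum_A|Y(\sigma(A))|=|Y(B)|-1$, as claimed. So the set output at a root is deficient. The set output for a pair is also deficient, because $B$ and $B'$ have the same parent.

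It remains to count the sets. For a vertex $v$, let $e(v)$ be the number of $\cB$-vertices minus the number of $\cA$-vertices in its subtree. Let $p(v)$ be the number of pairs formed at vertices of that subtree. Writing $[\,\cdot\,]$ for an indicator, we show by induction that
\[
e(B)\leq 2p(B)+[B\text{ is free}],\qquad e(A)\leq 2p(A)-1+[A\text{ has a spare child}].
\]
If $A$ has $q$ free children, then summing over all its children $B$ gives
\[
e(A)\leq-1+2\sum_B p(B)+q=2p(A)-1+(q\bmod 2).
\]
If $B$ has $u$ children without a spare child, then $e(B)\leq 1+2p(B)-u$, and $B$ is free exactly when $u=0$. This completes the induction. At the root $v$ of each tree, $e(v)$ is therefore at most twice the number of sets output in that tree. The values $e(v)$ at the roots sum to $\Delta$.
\end{proof}

\subsection{Comparing the Two Objectives}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
The sets $L(D)$ partition $V$, so $\overline{\bb}$ is feasible. Let $\Gamma=\cost(\cA)+\cost(\cB)$. For a point $y$, write $O_y=O(\hi(y))$, and define
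\[
e_y=\frac{1}{|O_y|}\sum_{x\in O_y}d_2(x,y),\qquad\qquad E=\sum_{y\in V}|\lo(y)|\,e_y .
\]
Averaging over a midpoint in $C$ gives $d_2(x,y)\leq(d(x,C)+d(y,C))/|C|$. Sum this over $x,y\in O(C)$ to get $|C|\sum_{y\in O(C)}e_y\leq 2\,d(O(C),C)$. Since $|\lo(y)|\leq|\hi(y)|$, we conclude that
\begin{equation}\label{eq:E}
E\leq 2\sum_C d(O(C),C).
\end{equation}

The constant terms of $\fn$ sum to at most $2\Gamma$. For the linear terms at $D$, we use $d(x,u)\leq\tau\,(d_2(x,y)+d(y,u))$:
\[
\sum_C\overline b_{CD}\,d(O(C),D)=\sum_{y\in L(D)}\frac{d(O_y,D)}{|O_y|}\leq\tau\Bigl(|D|\sum_{y\in L(D)}e_y+d(L(D),D)\Bigr).
\]
For the quadratic terms at $D$, we use $d(x,x')\leq\tau\,(d_2(x,y)+d(y,y')+d_2(y',x'))$:
\begin{align*}
\sum_{C\prec C'}\overline b_{CD}\,\overline b_{C'D}\,d(O(C),O(C'))
&=\sum_{\substack{y,y'\in L(D)\\ \hi(y)\prec\hi(y')}}\frac{d(O_y,O_{y'})}{|O_y|\,|O_{y'}|}\\
&\leq\tau\sum_{\{y,y'\}\subseteq L(D)}\bigl(e_y+d(y,y')+e_{y'}\bigr)\\
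&\leq\tau\Bigl(|D|\sum_{y\in L(D)}e_y+\cost(D)\Bigr).
\end{align*}
Summing over $D$ and applying~\eqref{eq:E},
\[
\fn(\overline{\bb})\leq\tau\Bigl(3\Gamma+2E+\sum_C d(L(C),C)\Bigr)\leq\tau\Bigl(3\Gamma+\sum_C\bigl(4\,d(O(C),C)+d(L(C),C)\bigr)\Bigr).
\]
Finally, $d(O(C),C)+d(L(C),C)=2\,\cost(C)$, so the right-hand side is at most $11\tau\Gamma$.
\end{proof}

\section{Solving the Convex Program}

We now prove Theorem~\ref{thm:convex}. Given a price $\lambda>0$ per cluster, call $\alpha\in\mathbb{R}^V$ \emph{$\lambda$-feasible} if
\begin{equation}\label{eq:dual}
\alpha(C)\leq\lambda+g(C,c)\qquad\text{for all }C\subseteq V\text{ and }c\in V.
\end{equation}

\begin{lemma}\label{lem:lmp}
For rational $\lambda>0$, one can compute in polynomial time a $\lambda$-feasible $\alpha$ and a clustering $\cC_\lambda$ with
\[
\cost(\cC_\lambda)\leq 64\tau\,\bigl(\alpha(V)-\lambda|\cC_\lambda|\bigr).
\]
\end{lemma}

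\begin{proof}[Proof of Theorem~\ref{thm:convex}]
By Claim~\ref{cl:star}, a $\lambda$-feasible $\alpha$ satisfies $\alpha(C)\leq\lambda+2\,\cost(C)$ for every $C$. Multiplying by an optimal solution of~\eqref{cvx} and summing gives $\alpha(V)\leq\lambda k+2\,\lp$. Hence
\begin{equation}\label{eq:lag}
0\leq\cost(\cC_\lambda)\leq 64\tau\,\bigl(2\,\lp+\lambda(k-|\cC_\lambda|)\bigr).
\end{equation}
Let $\cC_0$ be the partition into singletons. It has $n>k$ clusters and satisfies~\eqref{eq:lag} with $\lambda=0$. For $\lambda=2\,\cost(V)+1>2\,\lp$, inequality~\eqref{eq:lag} forces $|\cC_\lambda|\leq k$.

Bisect between these two values, keeping more than $k$ clusters at the lower endpoint $\lambda_B$ and at most $k$ at the upper endpoint $\lambda_A$. This does not require $|\cC_\lambda|$ to be monotone. Stop when $\lambda_A-\lambda_B\leq\eta/(64n)$, and set $\cA=\cC_{\lambda_A}$ and $\cB=\cC_{\lambda_B}$. The definition of $a$ gives $a(k-|\cA|)=(1-a)(|\cB|-k)\leq n$. Combining~\eqref{eq:lag} at the two endpoints with weights $a$ and $1-a$ yields
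\[
\fc(\bz)\leq 64\tau\,\bigl(2\,\lp+n(\lambda_A-\lambda_B)\bigr)\leq\tau\,(128\,\lp+\eta).\qedhere
\]
\end{proof}

The rest of the section proves Lemma~\ref{lem:lmp}.

\subsection{Dual Ascent and Filtering}

\paragraph{Ascent.} Let $U$ be the set of points whose value is not yet fixed, starting from $U=V$. In round $i=1,2,\ldots$, compute
\[
t_i=\min\left\{\frac{\lambda+g(C,c)-\alpha(C\setminus U)}{|C\cap U|}\;:\;c\in V,\ C\subseteq V,\ C\cap U\neq\emptyset\right\},
\]
and let $(Q_i,c_i)$ attain the minimum. Put $H_i=Q_i\cap U$, fix $\alpha_x=t_i$ for $x\in H_i$, and remove $H_i$ from $U$. Stop when $U$ is empty. We write $s_i=|Q_i|$ and $g_i=g(Q_i,c_i)$.

To compute the minimum, enumerate $c$, $s=|C|$ and $q=|C\cap U|$. The best set consists of the $q$ points of $U$ nearest to $c$ and the $s-q$ points outside $U$ with the largest values of $\alpha_u-s\,d(u,c)$. There are at most $n$ rounds, and each multiplies the common denominator by at most $n$. Singletons show that $t_i\leq\lambda$. So the ascent runs in polynomial time.

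\begin{claim}\label{cl:tight}
The final $\alpha$ is $\lambda$-feasible, and $0<t_1\leq t_2\leq\cdots$. For every $i$, we have $\alpha(Q_i)=\lambda+g_i$ and $s_it_i\geq\lambda$. For every $y\in Q_i$,
\[
\alpha_y\leq t_i,\qquad d(y,c_i)\leq\alpha_y/s_i,\qquad d(c_i,Q_i)\leq\alpha_y .
\]
\end{claim}

\begin{proof}
Let $t_0=0$. Suppose that~\eqref{eq:dual} holds before round $i$ when the points of $U$ are given the value $t_{i-1}$. By definition, $t_i$ is the largest common value on $U$ for which~\eqref{eq:dual} holds. So $t_i\geq t_{i-1}$, and feasibility is maintained. All values on $Q_i$ are fixed by the end of round $i$. They are at most $t_i$ and sum to $\lambda+g_i$, which gives $s_it_i\geq\lambda>0$.

Now subtract~\eqref{eq:dual} for $(Q_i\setminus\{y\},c_i)$ from the equality $\alpha(Q_i)=\lambda+g_i$. We obtain
\[
\alpha_y\geq d(c_i,Q_i)+(s_i-1)\,d(y,c_i).
\]
Since $d(c_i,Q_i)\geq d(y,c_i)$, both remaining inequalities follow.
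\end{proof}

\paragraph{Filtering.} Scan the rounds in increasing order. Suppose that, on reaching round $i$, some kept round $j<i$ has $Q_j\cap Q_i\neq\emptyset$ and $s_j\leq s_i$. Then discard $i$, and add $H_i$ to $W_j$ for one such $j$. Otherwise keep $i$ and set $W_i=H_i$. The final sets $W_j$ partition $V$.

\begin{claim}\label{cl:filter}
Let $j$ be a kept round.
\begin{enumerate}
\item[(a)] Every $x\in W_j$ has $\alpha_x\geq t_j$ and $d_3(x,c_j)\leq 3\alpha_x/s_j$.
\item[(b)] If $i>j$ is kept and $Q_i\cap Q_j\neq\emptyset$, then $s_i<s_j$.
\item[(c)] If $i>j$ is kept, then $W_i\cap Q_j=\emptyset$.
\end{enumerate}
\end{claim}

\begin{proof}
For (a), we have $x\in H_i$ for a round $i\geq j$ with $s_i\geq s_j$, and there is a point $y\in Q_i\cap Q_j$. Then $\alpha_y\leq t_j\leq t_i=\alpha_x$. By Claim~\ref{cl:tight}, each step of the walk $x,c_i,y,c_j$ has length at most $\alpha_x/s_j$. Part (b) restates the rule for keeping $i$. For (c), the points of $W_i$ were fixed in round $i$ or later, and those of $Q_j$ in round $j$ or earlier.
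\end{proof}

\subsection{Building the Clusters}\label{sec:build}

The values on $Q_j$ pay for one cluster, but the kept sets may overlap. We resolve an overlap in one of two ways. An existing cluster with few guests can take in more points cheaply. A cluster with many guests is funded by them, and can give up the shared points.

Formally, an \emph{opened} round $i$ has a cluster $M_i\cup T_i$, made up of \emph{members} $M_i\subseteq Q_i$ and \emph{guests} $T_i$. There are also clusters called \emph{bundles}, which never change once formed.

\begin{algo}[Clustering for a given $\lambda$]\label{alg:build}
Scan the kept rounds $j$ in \emph{decreasing} order. Let $G$ be the set of points of $W_j$ that are not yet in a cluster. If $G=\emptyset$, do nothing. Otherwise apply the first rule that fits.
\begin{enumerate}
\item \textbf{Split.} If $|G|\geq 2s_j$, partition $G$ into bundles with sizes in $[2s_j,4s_j)$.
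\item \textbf{Absorb.} If some opened $i$ has $M_i\cap Q_j\neq\emptyset$ and $\alpha(T_i)<2s_it_j$, add $G$ to $T_i$ for one such $i$.
\item \textbf{Open.} Remove the points of $Q_j$ from all member sets. Open $j$ with $M_j=Q_j$ and $T_j=G\setminus Q_j$.
\end{enumerate}
\end{algo}

When the scan reaches $j$, every guest and every bundle point belongs to some $W_i$ with $i>j$. By Claim~\ref{cl:filter}, these points lie outside $Q_j$ and have values at least $t_j$. So the clusters remain disjoint, and guests and bundle points never move. A point that has been placed stays in some cluster, and all of $W_j$ is placed after step $j$. The output $\cC_\lambda$ is therefore a clustering.

Let $P$ be the final set of guests and bundle points, and let $\gamma$ be the sum of $g_i$ over the opened rounds. Lemma~\ref{lem:lmp} follows immediately from the next two lemmas.

\begin{lemma}\label{lem:fund}
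$\alpha(V)-\lambda|\cC_\lambda|\geq\gamma+\alpha(P)/2$.
\end{lemma}

\begin{lemma}\label{lem:cost}
$\cost(\cC_\lambda)\leq\tau\,(\gamma+32\,\alpha(P))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fund}]
A bundle $S$ formed at step $j$ has $\alpha(S)\geq 2s_jt_j\geq 2\lambda$. Hence $\alpha(S)\geq\lambda+\alpha(S)/2$.

Next consider an opened round $i$. We claim that its final sets satisfy $\alpha(Q_i\setminus M_i)\leq\alpha(T_i)/2$. This is trivial if $i$ never loses a member. Otherwise, let $j$ be the first step of the scan at which it loses one. At that step $M_i$ met $Q_j$ but Absorb did not apply, so $\alpha(T_i)\geq 2s_it_j$. This remains true afterwards, since $T_i$ never shrinks. Each of the at most $s_i$ lost members lies in some $Q_{j'}$ with $j'\leq j$, and so has value at most $t_j$. This proves the claim. Consequently,
\[
\alpha(M_i\cup T_i)\geq\alpha(Q_i)+\alpha(T_i)/2=\lambda+g_i+\alpha(T_i)/2 .
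\]
Summing over all clusters proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
We first show that every guest $x\in T_i$ satisfies
\begin{equation}\label{eq:guest}
d_5(x,c_i)\leq 5\alpha_x/s_i .
\end{equation}
If $x$ became a guest when $i$ was opened, this follows from Claim~\ref{cl:filter}(a). Suppose instead that $x$ was absorbed at step $j$, and take $y\in Q_i\cap Q_j$. Then $\alpha_y\leq t_j\leq\alpha_x$, and $s_i<s_j$ by Claim~\ref{cl:filter}(b). Therefore
\[
d_5(x,c_i)\leq d_3(x,c_j)+d(c_j,y)+d(y,c_i)\leq\frac{3\alpha_x}{s_j}+\frac{\alpha_y}{s_j}+\frac{\alpha_y}{s_i}\leq\frac{5\alpha_x}{s_i}.
\]
Also, by~\eqref{eq:inside} and Claim~\ref{cl:filter}(a), every $S\subseteq W_j$ satisfies
\begin{equation}\label{eq:group}
\cost(S)\leq 3\tau\,\frac{|S|}{s_j}\,\alpha(S).
\end{equation}
We now bound the increase in cost at step $j$. Removing members from a cluster can only lower its cost.

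\emph{Split.} By~\eqref{eq:group}, the new bundles cost at most $12\tau\,\alpha(G)$ in total.

\emph{Absorb.} Here $|G|<2s_j$, so $\cost(G)\leq 6\tau\,\alpha(G)$. Let $K=M_i\cup T_i$ be the cluster before the step. Its guests have values at least $t_j$ and total value less than $2s_it_j$. Hence $|T_i|<2s_i$ and $|K|<3s_i$. Claim~\ref{cl:tight}, applied to a point of $Q_i\cap Q_j$, gives $d(c_i,Q_i)\leq t_j$. Together with~\eqref{eq:guest}, this yields
\[
\sum_{u\in K}d_5(u,c_i)\leq d(c_i,Q_i)+\frac{5\,\alpha(T_i)}{s_i}\leq 11\,t_j .
\]
By~\eqref{eq:cross} and~\eqref{eq:guest}, each $x\in G$ has $d(x,K)\leq\tau\,(15\alpha_x+11t_j)\leq 26\tau\alpha_x$. The total increase is at most $32\tau\,\alpha(G)$.

\emph{Open.} By~\eqref{eq:inside}, $\cost(Q_j)\leq\tau g_j$. The new guests $T=G\setminus Q_j$ number fewer than $2s_j$, so $\cost(T)\leq 6\tau\,\alpha(T)$. By~\eqref{eq:cross}, each $x\in T$ has $d(x,Q_j)\leq\tau\,(3\alpha_x+t_j)\leq 4\tau\alpha_x$. The total increase is at most $\tau\,(g_j+10\,\alpha(T))$.

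Each point of $P$ is charged at exactly one step, by at most $32\tau$ times its value. Each opened round $j$ is charged $\tau g_j$ once. The lemma follows.
\end{proof}

\section{Conclusion and Open Questions}

We have given a constant-factor approximation for min-sum $k$-clustering that uses no extra clusters and discards no points. The convex relaxation provides the lower bound and a mixture of two clusterings. The non-convex program provides the forest on which the mixture is rounded.

Two questions remain. The first is the right constant, since our factor is far from the hardness bound of~\cite{CKL21}. Determining the integrality gap of~\eqref{cvx} would be a natural first step. The second concerns the variant of~\cite{BOR21} in which a prescribed number of outliers may be left unclustered. We do not know how to obtain a constant factor there without exceeding that number.

\appendix
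\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:bkm}]
Let $\beta(C)=\min_{c\in F}|C|\sum_{x\in C}d(x,c)$, and let $\beta^\star$ be the optimal balanced $k$-median cost. Put $\rho_x=\min_{c\in F}d(x,c)$, and define a metric on $V$ by $d'(x,y)=d(x,y)+\rho_x+\rho_y$ for $x\neq y$. The min-sum cost of a cluster under $d'$ is
\[
\cost'(C)=\cost(C)+(|C|-1)\,\rho(C).
\]
Both $\cost(C)$ and $|C|\,\rho(C)$ are at most $\beta(C)$. Hence $\cost'(C)\leq 2\beta(C)$ and $\rho(V)\leq\beta^\star$.

In the other direction, take as center the point of $F$ nearest to $u$, and average over $u\in C$. This gives
\[
\beta(C)\leq 2\,\cost(C)+|C|\,\rho(C)\leq 2\,\cost'(C)+\rho(C).
\]
Theorem~\ref{thm:main}, applied to $d'$, therefore returns a clustering whose balanced $k$-median cost is at most $2\cdot 6000\cdot 2\beta^\star+\beta^\star$.
\end{proof}

\end{document}
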